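# Collapse of the interacting self-avoiding walk on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard, undirected, interacting self-avoiding walk on $\mathbb Z^2$ is collapsed at low temperature. An $n$-step walk has diameter and outer perimeter of order $\sqrt n$, and its partition function is $\exp(fn-\Theta(\sqrt n))$. This is the surface correction predicted by Owczarek, Prellberg and Brak. We also prove that the free energy exists at every temperature and equals that of polygons, and that the surface correction is absent at high temperature.

## 1. Results

A *contact* of a self-avoiding walk or polygon $\gamma$ in $\mathbb Z^2$ is an unused lattice edge joining two sites of $\gamma$. Let $\operatorname{con}(\gamma)$ be the number of contacts. For $\beta\ge0$ put
$$Z_n=\sum_\gamma e^{\beta\operatorname{con}(\gamma)},\qquad \mathbf P_{n,\beta}(\gamma)=Z_n^{-1}e^{\beta\operatorname{con}(\gamma)},$$
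where $\gamma$ ranges over $n$-step self-avoiding walks from the origin. This is the interacting self-avoiding walk (ISAW).

For even $n\ge4$, let $P_n$ be the same sum over $n$-edge polygons up to translation. Joining two polygons side by side, or deleting an extreme edge or site of a polygon, gives
$$P_nP_{n'}\le P_{n+n'},\qquad P_n\le\min(Z_{n-1},Z_{n-2}).\tag{1}$$
Hence $f=f(\beta)=\lim n^{-1}\log P_n=\sup n^{-1}\log P_n$ exists.

**Previous work.** ISAW is expected to form a compact globule for large $\beta$. Owczarek, Prellberg and Brak [9] conjectured that then $Z_n\sim B\mu^n\mu_1^{\sqrt n}n^g$ with $\mu_1<1$.

Collapse has been proved for simplified models. For partially directed walks, Carmona, Nguyen and Pétrélis [3] found the shape of the globule, and Legrand and Pétrélis [8] proved the conjectured formula with $g=-3/4$. Pétrélis and Torri [10] proved a collapse transition for prudent walks. Related results without self-avoidance are in [1, 2].

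For undirected self-avoiding walks, the free energy was known to exist for repulsive interactions [12] and for weak attraction in two variants of the model. Ueltschi [13] treats steps of infinite range, and Hammond and Helmuth [7] treat an attraction between parallel edges. The survey [4] lists as open both the existence of the free energy for general $\beta$ and the existence of a phase transition. To my knowledge both have remained open.

Let $\operatorname{Per}(\gamma)$ be the number of edges joining $\gamma$ to the unbounded component of its complement. Distances are measured in the sup norm, so an $n$-step walk satisfies $\sqrt n-1\le\operatorname{diam}\gamma\le\operatorname{Per}(\gamma)/2$.

**Theorem 1 (collapse).** *There are absolute constants $\beta_0,c,C>0$ such that, for $\beta\ge\beta_0$ and $n\ge n_0(\beta)$,*
$$e^{fn-C\beta\sqrt n}\le Z_n\le e^{fn-c\beta\sqrt n},$$
$$\mathbf P_{n,\beta}(\operatorname{Per}(\gamma)\ge t)\le e^{-c\beta t}\qquad\text{for all }t\ge C\sqrt n.$$
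*In particular, the diameter is of order $\sqrt n$ with probability tending to one. The bounds on $Z_n$ also hold for $P_n$ when $n$ is even.*

**Theorem 2 (free energy).** *For every $\beta\ge0$ and $n\ge2$ we have $Z_n\le e^{fn+C_\beta\sqrt n\log n}$. Consequently $n^{-1}\log Z_n\to f$.*

**Theorem 3 (weak attraction).** *There is $\beta_1>0$ such that $\sum_nZ_ne^{-fn}=\infty$ for $0\le\beta\le\beta_1$.*

The critical susceptibility $\sum_nZ_ne^{-fn}$ is therefore infinite for small $\beta$ and finite for large $\beta$. In this sense ISAW has a collapse transition. We do not prove uniqueness of the transition point, non-analyticity of $f$, or existence of the constants $\mu_1$ and $g$.

**Idea of the proof.** The globule has positive entropy even at zero temperature, and no expansion for its interior is available. A boundary of length $b$ costs energy $\beta b/2$. We must show that the enclosed region cannot recover this cost by having more free energy than its area warrants.

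To do so, we glue the region into a sample of the bulk. Since the lattice is bipartite, gluing forces vacancies. We show that on average they cost at most $\beta/2$ per unit length, up to a small error. Near-equality requires an almost frozen boundary layer, which loses entropy instead. This yields a Peierls estimate.

Filling holes by merging polygons is used in [5], and the reflection of walks goes back to [6]. The proof of Theorem 3 adapts the energy–entropy idea of [7, 13].

## 2. Weights and surgery

For $A\subset\mathbb Z^2$, let $\partial A$ be the set of edges with exactly one end in $A$. Let $A^{+t}$ be the set of sites within distance $t$ of $A$, and let $B_L$ be an $L\times L$ box.

A *graph* is a set of lattice edges with all degrees at most two. Its sites of positive degree are *occupied* and form a set $R$. All other sites are *vacant*. Paths are self-avoiding.

The *holes* of a path are the nearest-neighbour components of $\mathbb Z^2\setminus R$, including the unbounded one, called the *exterior*. The *perimeter* of a hole $h$ is $|\partial h|$. The set $\partial h$ is dual to a simple closed curve, its *contour*. At most $3^i$ contours of length $i$ cross a given edge. A bounded hole of perimeter $i$ has diameter at most $i$ and area at most $i^2$.

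Put $J=\beta/2$. For a real parameter $\lambda$, the weight of a finite graph is
$$w=\exp(\lambda|R|-J|\partial R|).$$
Counting the four edges at each site shows that, if $\gamma$ has $n$ edges,
$$w(\gamma)=e^{(\lambda-\beta)n+\beta\operatorname{con}(\gamma)}\times\begin{cases}1&\text{for a polygon,}\\ e^{\lambda-2\beta}&\text{for a path.}\end{cases}\tag{2}$$

### Switches

A *switch* is a pair of edges of a graph that are opposite sides of a unit square. *Flipping* it replaces them by the other two sides. If the two edges lie in different components, one of which is a cycle, the flip joins these components. It changes no degree.

Given finitely many disjoint switches, call two edges *linked* if one can pass between them along the graph and across switches. To *merge*, flip switches as long as one of them joins a cycle to another component. After merging, **each class of linked edges is either a single cycle or contains no cycle.**

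### Rooms

A *room* is a translate of $Q=[0,a]\times[0,b]$ with its four corner sites removed, where $a,b\ge40$. An edge is *inner* if both ends are in $Q$, and *entering* if exactly one is. Let $\mathcal O_i$ be the boundary cycle of $[i,a-i]\times[i,b-i]$.

**Lemma 4.** *Prescribe an even number of entering edges. One can choose inner edges so that all sites of $Q$ have degree $0$ or $2$, all sites of $\mathcal O_1$ are occupied, and all chosen inner edges are linked using switches of inner edges.*

*If the number of entering edges is odd, the same holds except that one prescribed corner of $\mathcal O_2$ has degree one.*

*Proof.* Call a site with exactly one entering edge a *terminal*. A site with two entering edges is the first or last site of a side, and we do not use it. Start with the cycles $\mathcal O_1$ and $\mathcal O_3$.

On a side with an even number of terminals, join them in consecutive pairs along that side.

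Suppose a side, say the bottom, has an odd number. Choose $s\in\{\lfloor a/2\rfloor,\lfloor a/2\rfloor+1\}$ so that $(s,0)$ is not a terminal of even rank. Remove $(s,0)$ from the list of terminals if it is one, and add it otherwise. Join the new list in consecutive pairs. Now $(s,0)$ has degree one. Choose $s'=s\pm1$ so that the edge $(s,0)(s',0)$ is unused. Replace the edge $(s,1)(s',1)$ by the two edges $(s,0)(s,1)$ and $(s',1)(s',2)$.

Every segment drawn along a side forms a switch with a remaining edge of $\mathcal O_1$. Each odd side has left one loose end near the middle of a side of $\mathcal O_2$. In the odd case, add the prescribed corner to these ends. Join them in pairs by alternate arcs of $\mathcal O_2$. Each such arc forms a switch with $\mathcal O_3$.

On each remaining arc of $\mathcal O_1$, choose an edge $e$ about a quarter of the way along a side. Let $e'$ and $e''$ be the edges of $\mathcal O_2$ and $\mathcal O_3$ facing it. If $e'$ is unused, its ends are vacant, and we replace $e''$ by the three-edge detour through $e'$. In both cases $(e,e')$ is a switch. Since $a,b\ge40$, all these switches can be chosen disjoint. They link every inner edge to $\mathcal O_3$. ∎

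To *rewire* a graph in $Q$, delete its inner edges, apply Lemma 4, and merge. This map is at most $e^{C|Q|}$-to-one and changes $\log w$ by at most $C(J+|\lambda|)|Q|$. For a path that has an inner edge, the result is:

- a path with the same endpoints, if neither endpoint is in $Q$;
- a path with one endpoint moved to the prescribed corner, if exactly that endpoint is in $Q$;
- a polygon, if both endpoints are in $Q$.

In a union of disjoint polygons, rewiring replaces all those having an inner edge by a single polygon.

### Corridors

Rooms may contain many vacancies. The next lemma glues along a straight seam with few of them. For a binary word $u$ and an interval $I$, define the *charge*
$$q_I(u)=\sum_{i\in I}(-1)^iu_i.$$

**Lemma 5.** *For every even $g\ge10$ there are an even $D\ge20g$ and a constant $C_g$ with the following property. Let $K$ be a rectangle with $D$ columns and $m\ge D$ rows. Prescribe the edges entering from the left and right by words $u,v\in\{0,1\}^m$. Then one can choose the other edges touching $K$ so that:*

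1. *All sites of $K$ have degree $0$ or $2$, and all edges touching $K$ are linked using switches inside $K$.*
2. *At least one edge leaves through the top and at least one through the bottom. The number leaving through the bottom has a prescribed parity.*
3. *The number of vacant sites of $K$ is at most*
$$\tfrac12\sum_I|q_I(u)-q_I(v)|+Cm/g+C_g.$$

*Here $I$ runs over the first $\lfloor m/g\rfloor$ consecutive intervals of $g$ rows, and $C$ is absolute.*

*Proof.* Split $K$ into *ladders*, each consisting of two columns. A ladder transforms the word of edges on its left into the word on its right. We build ladders from the following parts, placed on disjoint intervals of rows.

- *Copy.* Each row with letter $1$ is crossed by a strand. The strand may make a hairpin covering the run of zeros directly above it, or the run directly below it. If all hairpins point up, only the rows below the lowest $1$ are vacant. If the interval contains $11$, we point the hairpins away from that place, and no site is vacant.
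- *Toggle.* Two adjacent letters are both changed, using one path in a $2\times2$ square. The changes $00\leftrightarrow11$ leave no vacancy. The changes $10\leftrightarrow01$ leave one.
- *Link.* A factor $10^j1$, with $j\ge0$, is copied. The lower strand makes a hairpin over the zeros and the upper strand is straight. There is no vacancy, and the two strands form a switch.
- *Port.* The first or last letter is changed, by a strand that covers that row and leaves $K$ vertically.

**Preparation.** Put $n=\lfloor m/g\rfloor$. For $0\le i<n$, window $i$ consists of rows $ig+1,\dots,ig+4$. Window $n$ consists of the last four rows.

In the first ladder, cover each run of zeros from the top by toggles $00\to11$. Cover a leftover zero by a hairpin from the strand below it, if there is one. This costs at most two vacancies, and the resulting word contains no $00$.

In the second ladder, make the two middle letters of every window equal to $11$. This takes at most one toggle per window, namely $101y\to011y$ or $x101\to x110$. Copy the other rows. As there is no $00$, the cost is $O(1)$ vacancies per window. Call the resulting word $\tilde u$. Every strand in these two ladders reaches their right side.

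The mirror construction turns $v$ into $\tilde v$. The middle pairs of the windows are called *separators*. They divide the other rows into the first row, $n$ *blocks*, and the last row.

**Flexible words.** Call a word *flexible* if any $5g$ consecutive letters contain $11$. To such a word we may apply, in one ladder, any toggles, links and ports that are at least $5g$ rows apart. Copying the other rows costs $O(g)$ vacancies in total, all at the two ends.

In particular, $20g$ ladders suffice to link all strands of a flexible word. In ladder $j$, link each pair of consecutive ones whose lower row is congruent to $j$ modulo $20g$. We insert this linking stage before and after every ladder used below. Each of those ladders is crossed by some strand, and each of its strands reaches one of its sides. Hence all edges will be linked.

**From $\tilde u$ to $\tilde v$.** Apply one or two ports at the bottom, according to the prescribed parity. Apply one or two at the top, so that the number of ones has the same parity as in $\tilde v$.

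Three toggles in a window change its first and last letters and restore its separator. Do this in suitable windows, so that the number of ones in the first row, in each block, and in the last row has the same parity as in $\tilde v$. This costs $O(1)$ vacancies per window.

Now treat each block separately. Recode its letters by complementing those in odd rows. The charge of the block becomes the number of ones, up to a fixed constant. A toggle without a vacancy becomes an exchange of unequal neighbours. A toggle with a vacancy becomes $00\leftrightarrow11$. So two words with charges $q\equiv q'\pmod2$ are connected by $O_g(1)$ toggles at a cost of $|q-q'|/2$ vacancies. For each block except the last, $q$ and $q'$ differ by $O(1)$ from $q_I(u)$ and $q_I(v)$ for the corresponding interval $I$. The last block costs $O(g)$.

In both of these stages, work simultaneously on all windows or blocks in one residue class modulo $10$, taking the classes in turn. The words stay flexible and simultaneous toggles are at least $5g$ rows apart. The number of ladders is bounded in terms of $g$. Pad with copying ladders to reach a fixed width $D$. ∎

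## 3. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Take $\lambda=\beta-f$ and allow constants to depend on $\beta$. By (2), the polygons of any given length have total weight at most one, up to translation.

We first claim that, for $1\le k\le Cn$, the unions of at most $k$ disjoint polygons in a box of side $Cn$ have total weight at most $n^{Ck}$. If two polygons have adjacent sites, rewire in a $41\times41$ room centred there. This reduces the number of polygons, changes the weight by a bounded factor, and is at most $n^C$-to-one. After at most $k$ steps no two polygons touch. The weight then factorizes, and each polygon contributes at most $n^C$. This proves the claim.

Consider an $n$-step path from $x$ to $y$. By averaging, there are two adjacent columns, between $50$ and $C\sqrt n$ to the left of $x$, containing $O(\sqrt n)$ of its sites. Rewire in a horizontal room of area $O(\sqrt n)$ to move $x$ into one of them. Then move $y$ in the same way into a pair of rows containing $O(\sqrt n)$ sites. These operations cost a factor $e^{C\sqrt n}$. If either produces a polygon, the claim applies.

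Otherwise, cut along the line between the two columns and the line between the two rows. Each quadrant carries paths with $O(\sqrt n)$ edges dangling across its two sides. Give each of the two endpoints an extra dangling edge across its line, or delete it if it already has that edge. The weight factorizes over the quadrants up to $e^{C\sqrt n}$.

Fix the lines, endpoints and dangling edges, in at most $n^{C\sqrt n}$ ways. Let $S$ be the total weight of the possible contents of one quadrant. Any four such contents, reflected into the four quadrants, fit together into $O(\sqrt n)$ disjoint polygons. The claim gives $S^4\le n^{C\sqrt n}$. Multiplying over the quadrants gives the upper bound. The limit follows from (1). ∎

*Proof of Theorem 3.* Let $\beta\le1$, so that $0\le f\le3$. Give an $n$-step walk the weight $a(\gamma)=e^{-fn+\beta\operatorname{con}(\gamma)}$. Suppose that $\chi=\sum_nZ_ne^{-fn}$ is finite.

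Fix a walk $\gamma$. Let $\gamma'$ be a self-avoiding continuation that makes $d$ contacts with $\gamma$. Choose $r\ge cd-C$ sites of $\gamma$ adjacent to $\gamma'$, at distance at least $200$ from each other and from the endpoints of $\gamma'$. For each subset $S$ of these sites, rewire $\gamma'$ alone in the $41\times41$ rooms centred on $S$. The resulting walk $\gamma'_S$ satisfies $a(\gamma'_S)\ge c^{|S|}a(\gamma')$.

The walk $\gamma$ must meet the ring $\mathcal O_1$ of each room. So $\gamma'_S$ meets $\gamma$ in every chosen room, and elsewhere only at its starting point. Thus $\gamma'_S$ determines $|S|$, and determines $(\gamma',S)$ up to $C^{|S|}$ choices. For small $\beta$ it follows that
$$\chi\ge\sum_{\gamma',S}C^{-|S|}a(\gamma'_S)\ge\sum_{\gamma'}(1+c)^ra(\gamma')\ge c\sum_{\gamma'}e^{\beta d}a(\gamma').$$

Hence the continuations of any walk multiply its weight by at most $C\chi$ in total. Splitting a walk into $j+1$ pieces gives
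$$\sum_n\binom{n+j}{j}Z_ne^{-fn}\le\chi(C\chi)^j.$$
Multiply by $t^j$ and sum over $j$. For small $t>0$ we get $\sum_nZ_ne^{-fn}(1-t)^{-n-1}<\infty$, contradicting (1) and the definition of $f$. ∎

## 4. The dense phase

From now on, $c$ and $C$ denote positive absolute constants. We take a small absolute $\varepsilon>0$, on which these constants do not depend. Put $g=2\lceil5/\varepsilon\rceil$ and let $D$ be given by Lemma 5. We assume $J$ is large in terms of $\varepsilon$.

A *configuration* on a finite set $A$ is an acyclic set of edges touching $A$ in which every site of $A$ has degree $0$ or $2$. Each site thus has seven possible states. The *restriction* of a graph to $A$ consists of its edges touching $A$.

Define $w_A$ like $w$, counting only sites in $A$ and edges with both ends in $A$. Let $\Xi(A)$ be the sum of $w_A$ over configurations. It is submultiplicative over disjoint sets, so
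$$p(\lambda)=\lim_{L\to\infty}L^{-2}\log\Xi(B_L)=\inf_LL^{-2}\log\Xi(B_L)$$
exists. It is convex in $\lambda$.

Let $\Phi_r$ count the configurations on $B_r$ with no vacancy, and put $h_0=\lim r^{-2}\log\Phi_r$. Then $\frac16\log2\le h_0\le\log6<2$. For the lower bound, run two strands along the outer rows of a strip of three rows. In each pair of columns, either strand may cover the middle row by a hairpin. Clearly $p\ge\max(0,h_0+\lambda)$.

Let $\Xi'\ge\Xi$ be the partition function with $J/2$ in place of $J$. For $\lambda\le0$,
$$\Xi'(B_r)\le1+\Phi_re^{\lambda r^2}+7^{r^2}e^{-J/2}.$$
For a large $r=r(\varepsilon)$ and all large $J$, the right side is at most $\exp\big((\max(0,h_0+\lambda)+\varepsilon^6)r^2\big)$. Any finite $A$ can be tiled by $r$-boxes apart from $C_\varepsilon|\partial A|$ sites. Thus, for $\lambda\le0$,
$$0\le p-\max(0,h_0+\lambda)\le\varepsilon^6,\qquad \Xi'(A)\le e^{(p+\varepsilon^6)|A|+C_\varepsilon|\partial A|}.\tag{3}$$
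Up to a factor $C_\varepsilon$, the second bound also covers restrictions of paths with two fixed endpoints. To see this, remove those two sites from $A$.

Define
$$\lambda_*=\inf\{\lambda:\ p'_+(\lambda)\ge1-\varepsilon^2\},$$
where $p'_+$ is the right derivative. By (3) and convexity, $-2\le\lambda_*\le-h_0/2$. Also $p'_+(\lambda_*)\ge1-\varepsilon^2$.

**We now fix $\lambda=\lambda_*$ and write $p=p(\lambda_*)\ge0$.** We will prove in Section 7 that $p=0$.

A *repeat* is a pair of opposite sides of a unit square that are both present or both absent. We write $\mathsf H$ for Shannon entropy.

**Lemma 6.** *There is a random acyclic graph $\omega$ on $\mathbb Z^2$, with all degrees $0$ or $2$ and with a law invariant under all lattice symmetries, such that:*

1. *A given site is vacant with probability at most $\varepsilon^2$.*
2. *For every finite $A$, the restriction $\omega_A$ satisfies $\mathsf H(\omega_A)+\mathbb E\log w_A(\omega)\ge p|A|$.*
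3. *A given pair of opposite sides is a repeat with probability at least an absolute constant $\kappa>0$.*

*Proof.* For $\lambda'>\lambda_*$, tile the plane with independent samples of the Gibbs measure on $B_L$, viewed as arrays of site states, and shift uniformly. Take a weak limit as $L\to\infty$, and then one as $\lambda'\downarrow\lambda_*$. The limit is invariant and is supported on acyclic graphs with degrees $0$ or $2$.

By convexity its density $\rho$ is at least $p'_+(\lambda_*)$, which gives the first property. Let $h$ be its entropy per site and $e$ the mean number of edges of $\partial R$ per site. Upper semicontinuity of entropy gives $h+\lambda\rho-Je\ge p$. The chain rule in lexicographic order gives $\mathsf H(\omega_A)\ge h|A|$, and the second property follows.

Finally, $h\ge-\lambda\rho\ge h_0/4$. The edges in a box are determined by the positions of the repeats and one bit per row and column. So $h$ is at most twice the binary entropy of the repeat probability, which gives the third property. ∎

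## 5. The gluing bound

Fix distinct sites $x,y$, the endpoints of our paths. We associate to them zero or two lines, called *cuts*.

- If $|x-y|\le10D$, there are no cuts.
- If $|x_1-y_1|>10D$, the cuts are the vertical lines at $x_1+\frac12$ and $y_1+\frac12$.
- Otherwise, they are the horizontal lines at $x_2+\frac12$ and $y_2+\frac12$.

Let $\nu(A)$ be the number of vacant sites of $A$ adjacent to a cut.

Call $\Lambda$ *regular* if it is a finite union of cells of a rectangular grid of dual lines satisfying three conditions. The spacings are at least $J/4$. No grid line is within $100D$ of $x$ or $y$. The four cells at a grid vertex never form a checkerboard pattern.

For a graph $\sigma$ restricted to $\Lambda$, let $\operatorname{rep}(\partial\Lambda)$ count the repeats with both edges in $\partial\Lambda$. Put
$$\operatorname{cost}(\sigma)=|\partial\Lambda|-\kappa\operatorname{rep}(\partial\Lambda)+\#\{\text{vacant sites of }\Lambda\text{ adjacent to }\Lambda^c\}+\nu(\Lambda).$$

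**Proposition 7.** *Let $\Lambda$ be regular. Let $\sigma$ range over the restrictions to $\Lambda$ of paths from $x$ to $y$ that visit every component of $\Lambda^c$. Then*
$$S:=\sum_\sigma w_\Lambda(\sigma)e^{-J\operatorname{cost}(\sigma)}\le\exp\big(p|\Lambda|+C\varepsilon J|\partial\Lambda|\big).$$

*Proof.* The sum is at most the product of the corresponding sums for the components of $\Lambda$. So assume that $\Lambda$ is connected, that $S>0$, and that the cuts, if any, are vertical.

**The network.** Cut $\Lambda$ along the cuts and pull the parts apart, opening gaps of width $D$. An edge of $\sigma$ crossing a cut now enters the gap from both sides. Along each boundary curve of the resulting set, gaps included, lay a band of width $D$ outside the set.

There is a $D\times D$ junction square at each corner of a band, and wherever a gap meets a band. Put a concentric room of side $3D$ on each junction square.

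Cover each endpoint lying in $\Lambda$ by one more room. If there are cuts, use a room of side $3D$ centred in the adjacent gap. If there are none, use a single room of side $30D$ centred at $x$, which covers both endpoints.

The rooms are disjoint, and there are at most $C|\partial\Lambda|/J$ of them. What remains of the bands and gaps consists of corridors of width $D$ and length at least $D$. Each joins the middles of sides of two rooms. The rooms and corridors form the *network*.

Place copies of this picture periodically in the plane. Choose one period so that a lowest room of each copy lies directly above a highest room of the previous copy, with $D$ rows between them. Join these two rooms by another corridor, so that the copies form *chains*. Choose the other period horizontal and large.

Fix a large box $B_M$. From each chain meeting it, keep a finite stretch that contains all its copies near $B_M$ and ends far outside $B_M$.

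**Filling the network.** On the copies of $\Lambda$, outside the rooms, place independent samples $\sigma_i$ of the law $S^{-1}w_\Lambda e^{-J\operatorname{cost}}$. On the sites outside all copies and networks, place one independent sample $\omega$ from Lemma 6. Each site keeps its incident edges. This prescribes the edges entering the network.

Each component of the network receives an even number of edges. For the edges of $\omega$, this holds because they cross closed curves and all degrees of $\omega$ are even. For $\sigma_i$, an inner band not met by a cut surrounds neither or both endpoints, and an isolated room contains both. These components therefore receive an even number. The only other component in the copy contains the outer band and all gaps. It also receives an even number, since all retained sites have even degree.

Fill the corridors using Lemma 5. Changing the parity prescribed for a corridor changes the parity at both of its rooms. Working along a spanning tree of each component, we can thus arrange that every room has an even number of entering edges. Fill the rooms using Lemma 4, and merge.

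**Absence of cycles.** Each corridor sends an edge into both of its rooms. So within one component of the network, all corridor edges and all inner edges of rooms are linked. The sample $\sigma_i$ comes from a single path visiting every component of $\Lambda^c$. Its retained pieces therefore link all components of the network in its copy.

The network of a chain thus lies in one linked class. After merging, this class is acyclic or is a single cycle reaching far outside $B_M$.

A cycle in any other class would use no corridor and no inner edge. Two edges entering the same site of a room come from the same sample. Such a cycle would therefore belong to $\omega$ or to one $\sigma_i$, which is impossible. Hence the restriction $\Omega$ of the final graph to $B_M$ is a configuration.

**Energy of the network.** Consider an interval $I$ of $g$ rows in a corridor along $\partial\Lambda$. Its word $u$ comes from $\sigma_i$, and its word $v$ comes from $\omega$. Let $r(u)$ count the equal adjacent letters of $u$ in $I$.

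The Hamming distance from $u|_I$ to the nearest alternating word is $g/2-|q_I(u)|$. Each wrong letter causes at most two repeats, so
$$2|q_I(u)|\le g-r(u).$$
Since $g$ is even, reflecting $I$ changes the sign of the charge. Thus $q_I(v)$ has a symmetric law, and it is independent of $u$. We use $\frac12(|a-b|+|a+b|)=\max(|a|,|b|)$ and $\min(r,r')\ge rr'/g$. Conditionally on $u$, they give
$$2\,\mathbb E|q_I(u)-q_I(v)|\le g-\mathbb E\min(r(u),r(v))\le g-\kappa r(u)+1.\tag{4}$$

A vacancy lies on at most four edges of $\partial R$. So (4) bounds the expected energy of the main term in Lemma 5. In a gap we have $u=v$, and this term vanishes.

The other edges of $\partial R$ touching a corridor end at a vacant site next to it. Such sites in $\Lambda$ are counted in $\operatorname{cost}(\sigma_i)$, and those of $\omega$ have density at most $\varepsilon^2$.

The corridors of one copy have total length at most $C|\partial\Lambda|$. Rooms, corridor ends and the constants $C_g$ contribute at most $C_\varepsilon|\partial\Lambda|/J$ edges. The intervals $I$ miss at most $|\partial\Lambda|/g+C_\varepsilon|\partial\Lambda|/J$ repeats. Altogether, the expected number of edges of $\partial R$ touching the network of one copy is at most
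$$\mathbb E\operatorname{cost}(\sigma_i)+C\varepsilon|\partial\Lambda|.\tag{5}$$

**Counting.** Let $n_M$ be the number of copies inside $B_M$. It is of order $M^2$. Let $A\subset B_M$ be the set of sites carrying $\omega$. The network of one copy has area at most $C_\varepsilon|\partial\Lambda|\le\varepsilon J|\partial\Lambda|$, so
$$|A|\ge M^2-n_M(|\Lambda|+\varepsilon J|\partial\Lambda|)-O(M).$$

The configuration $\Omega$ determines $\omega_A$, and it determines each of these $n_M$ samples $\sigma_i$ outside the rooms. Moreover,
$$\mathsf H(\sigma_i)+\mathbb E\log w_\Lambda(\sigma_i)-J\,\mathbb E\operatorname{cost}(\sigma_i)=\log S.$$
The Gibbs inequality, Lemma 6 and (5) now give
$$\log\Xi(B_M)\ge\mathsf H(\Omega)+\mathbb E\log w_{B_M}(\Omega)\ge p|A|+n_M\big(\log S-C\varepsilon J|\partial\Lambda|\big)-O(M).$$
The left side is $pM^2+o(M^2)$. Letting $M\to\infty$ proves the proposition. ∎

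## 6. The Peierls bound

We need a lattice version of Sz.-Nagy's inequality for parallel sets [11].

**Lemma 8.** *If $H$ has finite complement and at most $N$ components, then $|\partial(H\cup(H+e))|\le|\partial H|+2N$ for each coordinate unit vector $e$. In particular, $|\partial H^{+t}|\le|\partial H|+8tN$.*

*Proof.* By intersecting with a large box, it suffices to treat finite $H$. Take $e=e_1$, and put $H_1=H+\{0,e_1\}$, $H_2=H+\{0,e_2\}$ and $H_{12}=H_1+\{0,e_2\}$.

Passing from $H$ to $H_1$ does not increase the number of horizontal runs, hence of horizontal boundary edges. The number of vertical boundary edges increases by $2(|H_{12}|-|H_1|-|H_2|+|H|)$. The bracket counts corners minus sides plus faces in the union of closed unit squares centred on $H$. It is the Euler characteristic of that union, which is at most $N$. ∎

Put $k=\lceil J/\varepsilon^3\rceil$.

**Proposition 9.** *There is an absolute $c_0>0$ with the following property. Let $V$ be finite, and suppose every component of $V^c$ has perimeter at least $k$. Let $\gamma$ range over the paths from $x$ to $y$ for which every component of $V^c$ is a hole. Then*
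$$\sum_\gamma w(\gamma)e^{-J\nu(V)}\le\exp\big(p|V|-c_0J|\partial V|\big).$$

*Proof.* Put $\ell=8\lceil J/8\rceil$. Let $N\le|\partial V|/k$ be the number of components of $V^c$.

**Step 1: absorbing nearby holes.** Put $H_0=V^c$. Let $H_{i+1}$ be the union of $H_i^{+2\ell}$ and all holes meeting it. Let $b_i$ be the total perimeter of the holes contained in $H_i$. Let $j$ be the first index with $b_{j+1}\le(1+\varepsilon^2)b_j$, and put $b=b_j\ge|\partial V|$.

Every component of $H_i$ contains a component of $V^c$. For $i\le j$ we have $b_i\ge(1+\varepsilon^2)^ib_0$, and hence $(i+1)\ell N\le2\varepsilon b_i$. Lemma 8 gives
$$|\partial H_i^{+s}|\le b_i+16(i+1)\ell N\le(1+C\varepsilon)b_i\qquad(0\le s\le2\ell).$$
The *collars* $E_i=H_i^{+2\ell}\setminus H_i$ therefore satisfy
$$|E_i|\le CJb_i,\qquad\sum_{i\le j}b_i\le2b/\varepsilon^2.\tag{6}$$

A vacant site of $E_j$ lies in a hole $h$ absorbed at step $j+1$, and is within $2\ell$ of its contour. Each such hole contributes at most $C\ell|\partial h|$ sites. For $|\partial h|\le\ell$ this follows from $|h|\le|\partial h|^2$, and otherwise from the connectedness of the contour. So $E_j$ has at most $C\varepsilon^2\ell b$ vacant sites.

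**Step 2: straightening the boundary.** Tile the plane by $\ell$-boxes, and let $H^\square$ be the union of those meeting $H_j$. A box belongs to $H^\square$ exactly when its lower left corner lies in $H'=H_j-[0,\ell-1]^2$.

If only one of two adjacent boxes belongs to $H^\square$, the segment between their corners contains an edge of $\partial H'$. For a uniformly shifted tiling, a given edge lies on such a segment with probability at most $1/\ell$. Hence some shift gives
$$|\partial H^\square|\le|\partial H'|\le|\partial H_j|+4\ell N.$$
Fix such a shift. Put $\Lambda_s=\mathbb Z^2\setminus(H^\square)^{+s}$ and $F_s=\Lambda_s\setminus\Lambda_{s+1}$. For $\ell/8\le s\le\ell/4$, Lemma 8 gives
$$|\partial\Lambda_s|\le(1+C\varepsilon)b.\tag{7}$$

The set $\Lambda_s$ is a union of cells of the grid whose lines lie at distance $s$ on either side of the tiling lines. This grid has spacings at least $\ell/4$. A cell belongs to $\Lambda_s$ exactly when all the one, two or four boxes it meets lie outside $H^\square$. This excludes checkerboard patterns.

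Each component of $\Lambda_s^c$ contains a component of $V^c$ together with its neighbours, so $\gamma$ visits it. The layers $F_s$ are disjoint subsets of $E_j$, and each is a disjoint union of lattice cycles.

Call $s\in[\ell/8,\ell/4]$ *admissible* if $F_s$ has at most $\varepsilon b$ vacant sites and no grid line is within $100D$ of $x$ or $y$. Then $\Lambda_s$ is regular. By Step 1, at most $C\varepsilon\ell$ values of $s$ are not admissible.

**Step 3: counting the geometric data.** We record the holes absorbed up to step $j$, the shift, the set of admissible values, and one admissible value $t$ chosen in Step 4.

For given $b$, there are at most $2^b$ sequences $b_0<\dots<b_j=b$. The contour of a hole absorbed at step $i+1$ crosses an edge touching $E_i$. Weighting each contour by $e^{-\varepsilon J\cdot\text{length}}$, we see that the number of possible families of such holes is at most
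$$e^{\varepsilon J(b_{i+1}-b_i)}\exp\Big(4|E_i|\sum_{m\ge4}3^me^{-\varepsilon Jm}\Big)\le e^{\varepsilon J(b_{i+1}-b_i)+b_i}.$$
The other data take at most $\ell^32^\ell$ values. By (6), there are at most $e^{C\varepsilon Jb}$ choices in all.

**Step 4: the weight for fixed data.** Let $V'$ be $V$ with the holes absorbed up to step $j$ removed. Then $R\subset V'$, and the $b$ edges of $\partial V'$ belong to $\partial R$. For any partition of $V'$ into sets $A$, therefore,
$$w(\gamma)\le e^{-Jb}\prod_Aw_A(\gamma).\tag{8}$$

Each set $U_s=V'\setminus\Lambda_s$ lies in the union of the collars, and $|\partial U_s|\le3b$. By (3) and (6), the possible restrictions of $\gamma$ to $U_s$ have total weight at most
$$\exp(p|U_s|+C\varepsilon Jb).\tag{9}$$
Let $c_1\le1/4$ be a small absolute constant, chosen below before $\varepsilon$.

*Case A: some admissible $t$ satisfies $|\partial\Lambda_t|-\kappa\operatorname{rep}(\partial\Lambda_t)\le(1-c_1)b$.*

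The cost of $\gamma$ on $\Lambda_t$ is then at most $(1-c_1+\varepsilon)b+\nu(V)$. Apply (8) to $V'=U_t\sqcup\Lambda_t$, and use (9) and Proposition 7. The sum of $w(\gamma)e^{-J\nu(V)}$ over these paths is at most
$$\exp\big(p|V|-(c_1-C\varepsilon)Jb\big).$$

*Case B: there is no such $t$.*

By (7), every admissible $s$ has $|\partial\Lambda_s|\ge3b/4$ and $\operatorname{rep}(\partial\Lambda_s)\le2c_1b/\kappa$. Let $t$ be the largest admissible value, and put $F=\Lambda_{\ell/8}\setminus\Lambda_t$. We show that $F$ carries too little entropy.

The edges of $\gamma$ in $\partial\Lambda_s$ are determined by the positions of the repeats and one bit for each of the at most $Cb/J$ sides. Once the edges between layers are known, the parities of the degrees determine the edges within each cycle of a layer, up to two choices.

Choose $c_1$ small in terms of $\kappa$ and $h_0$. Then each admissible $s$ contributes at most
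$$2^{Cb/J}\sum_{i\le2c_1b/\kappa}\binom{2b}{i}\le e^{h_0b/10}$$
choices. Every other $s$ contributes at most $2^{3b}$.

An admissible layer has at least $b/2$ occupied sites. Since $\lambda\le-h_0/2$, these contribute a factor at most $e^{-h_0b/4}$. The set $F$ contains at least $\ell/10$ admissible layers and at most $C\varepsilon\ell$ others. So the possible restrictions to $F$ have total weight at most $e^{-cJb}$.

The cost of $\gamma$ on $\Lambda_t$ is at most $(1+C\varepsilon)b+\nu(V)$. Apply (8) to $V'=U_{\ell/8}\sqcup F\sqcup\Lambda_t$, and use (9) and Proposition 7. This gives the bound $\exp(p|V|-(c-C\varepsilon)Jb)$.

Take $\varepsilon$ small. Summing over the two cases, the data, and $b\ge|\partial V|$ completes the proof. ∎

## 7. Holes and the vanishing of the pressure

From now on, $L$ is large in terms of $J$. For a path in $B_L$ and $m\ge k$, let $V_m\subset B_L$ be the complement of the exterior and of all holes of perimeter at least $m$. Let $b(m)$ be the total perimeter of the bounded holes removed.

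Since $\nu(V_m)\le4L$, Proposition 9 gives
$$\sum_{\gamma\subset B_L}w(\gamma)\,e^{b(m)+p(L^2-|V_m|)}\le\exp\big(pL^2+CJL+L^2e^{-m}\big).\tag{10}$$
Indeed, the endpoints and the exterior contour contribute a polynomial factor. The sum over the other contours is at most
$$\exp\Big(CL^2\sum_{i\ge m}3^ie^{-(c_0J-1)i}\Big)\le\exp(L^2e^{-m}).$$
Paths with $\operatorname{Per}<k$, to which Proposition 9 does not apply, contribute only $O_J(L^2e^{pL^2})$.

Let $A_M(\gamma)$ be the total area of the bounded holes of perimeter at most $M$.

**Lemma 10.** *For $k\le M\le L$, the paths in $B_L$ with $A_M\ge\varepsilon^2L^2/4$ have total weight at most $\exp(pL^2+CJL-\varepsilon^6L^2/M)$.*

*Proof.* Put $\tau=\varepsilon^2L^2/(16M)$. By (10), outside a set of weight at most $M\exp(pL^2+CJL-\tau)$ we have $b(m)\le\tau+L^2e^{-m}$ for all $k\le m\le M$. The holes with perimeter in $[k,M]$ then have area at most
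$$\sum_h|\partial h|^2\le k\,b(k)+\sum_{m=k+1}^Mb(m)\le M\tau+(k+1)e^{-k}L^2\le\varepsilon^2L^2/8.$$

The holes of perimeter less than $k$ have area at most $k|\partial R|$. By the bound on $\Xi'$ in (3), the paths with $k|\partial R|\ge\varepsilon^2L^2/8$ have total weight at most
$$\exp\big((p+\varepsilon^6)L^2+C_\varepsilon L-J\varepsilon^2L^2/(16k)\big).$$
Finally, $J\varepsilon^2/(16k)\ge\varepsilon^5/32\ge2\varepsilon^6$. ∎

We can *close* any configuration on $B_L$ into a polygon in $B_{L+4}$. Its dangling edges end at an even number of distinct sites of the ring around $B_L$. Join these in consecutive pairs along that ring, add the whole next ring, and merge. The resulting map is injective and changes the logarithm of the weight by at most $CJL$. Deleting an edge of the outer ring gives a path.

**Proposition 11.** $p=0$.

*Proof.* Suppose $p>0$. Fix $M\ge k$ with $e^{-M}\le p\varepsilon^2/8$. By (10), the paths in $B_L$ with $L^2-|V_M|\ge\varepsilon^2L^2/4$ have total weight at most $\exp(pL^2+CJL-p\varepsilon^2L^2/8)$.

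Combine this with Lemma 10. For some $\alpha>0$, the paths with $|R|\le(1-\varepsilon^2/2)L^2$ have total weight at most $e^{(p-2\alpha)L^2}$. By closing, the configurations on $B_L$ with density at most $\rho=1-2\varepsilon^2/3$ have total weight at most $e^{(p-\alpha)L^2}$. For $s>0$ it follows that
$$p(\lambda_*-s)\le\max(p-\alpha,\ p-\rho s).$$
So the left derivative of $p$ at $\lambda_*$ is at least $\rho>1-\varepsilon^2$. This contradicts the definition of $\lambda_*$. ∎

## 8. Proof of Theorem 1

It remains to remove the term $\nu$ from Proposition 9, and to prove a lower bound at fixed length.

**Lemma 12.** *For $L$ and $t$ large in terms of $J$, the paths from the origin satisfy*
$$\sum_{\operatorname{diam}\gamma=L}w(\gamma)\le e^{-cJL},\qquad\sum_{\operatorname{Per}(\gamma)=t}w(\gamma)\le e^{-cJt}.$$

*Proof.* Consider paths of diameter $L$, with endpoints $x,y$. If there are no cuts, then $\nu=0$. Apply Proposition 9 with $V^c$ the exterior, and sum over its contour, which has length at least $2L$.

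Otherwise we may assume by symmetry that $y_1-x_1>10D$. Put $M=\lceil\theta L\rceil$, with $\theta>0$ small in terms of $\varepsilon$ and $J$. Call a bounded hole *small* if its perimeter is at most $M$. By averaging, we can choose
$$x_1'\in[x_1-2\varepsilon L,\,x_1-\varepsilon L],\qquad y_1'\in[y_1+\varepsilon L,\,y_1+2\varepsilon L]$$
so that the columns $x_1',x_1'+1,y_1',y_1'+1$ contain at most $CA_M(\gamma)/(\varepsilon L)$ sites of small holes.

Rewire in two disjoint rooms of height $41$ to move the endpoints into columns $x_1'$ and $y_1'$. Counting both multiplicity and change of weight, this costs at most $e^{C\varepsilon JL}$. The new path $\gamma'$ lies in a fixed box of side $3L$ and has $\operatorname{Per}(\gamma')\ge L$. The small holes of $\gamma$ and $\gamma'$ agree at distance more than $M+1$ from the rooms.

If $A_M(\gamma)\ge3\varepsilon^2L^2$, then
$$A_M(\gamma')\ge3\varepsilon^2L^2-CML\ge\varepsilon^2(3L)^2/4.$$
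By Lemma 10 and Proposition 11, these $\gamma'$ have total weight at most $\exp(CJL-\varepsilon^6L/\theta)\le e^{-JL}$.

If $A_M(\gamma)<3\varepsilon^2L^2$, put $V=V_{M+1}(\gamma')$. Every vacant site of $V$ lies in a small hole of $\gamma'$. So for $\gamma'$ we have $\nu(V)\le C\varepsilon L+CM\le C\varepsilon L$. Apply Proposition 9 and sum over endpoints and contours as in (10). These $\gamma'$ have total weight at most
$$L^Ce^{C\varepsilon JL}\exp(9L^2e^{-M})\sum_{i\ge L}3^ie^{-c_0Ji}\le e^{-c_0JL/2}.$$
This proves the first bound.

For the second, the paths with diameter at least $c_0t/10$ are covered by the first bound. For the others, take $V^c$ to be the exterior. Then $\nu(V)\le4(\operatorname{diam}\gamma+1)\le c_0t/2$. Proposition 9 bounds their total weight by $t^C3^te^{-c_0Jt/2}$. ∎

**Upper bound.** An $n$-step path has $\operatorname{Per}\ge\sqrt n$. By Lemma 12 and (2), for large $n$,
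$$Z_ne^{(\lambda_*-\beta)n}\le e^{-cJ\sqrt n}.\tag{11}$$

**Lower bound.** By Lemma 12, the paths from the origin have finite total weight. Closing configurations therefore gives $\Xi(B_L)\le e^{C_1JL}$ for large $L$, with $C_1$ absolute.

Put $s=3C_1J/L$. By convexity and Proposition 11, $p(\lambda_*+s)\ge(1-\varepsilon^2)s$. So at parameter $\lambda_*+s$ the partition function of $B_L$ is at least $e^{2.9C_1JL}$. Configurations with $|R\cap B_L|<L^2/2$ contribute at most $e^{sL^2/2+C_1JL}=e^{2.5C_1JL}$ to it. The remaining configurations thus have total weight at least one at $\lambda_*+s$, and at least $e^{-3C_1JL}$ at $\lambda_*$.

Write $\pi_n=P_ne^{(\lambda_*-\beta)n}$. Closing these configurations shows that, for every large $L$, some even $n_L\in[L^2/2,(L+4)^2]$ satisfies $\pi_{n_L}\ge e^{-CJL}$.

Given a large even $n$, take $L=\lfloor\sqrt{n-4}\rfloor-4$. Then $4\le n-n_L\le2n/3$, and (1) gives
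$$\pi_n\ge e^{-CJ\sqrt n}\,\pi_{n-n_L}.$$
Iterate until the remainder is bounded in terms of $J$. The exponents are dominated by a geometric series, so for large even $n$,
$$\pi_n\ge e^{-CJ\sqrt n}.\tag{12}$$

By (1), the bounds (11) and (12) each hold for both walks and polygons, after adjusting constants. They imply $\lambda_*=\beta-f$, and so give the stated bounds on $Z_n$ and $P_n$.

Finally, Lemma 12 and the lower bound give, for $t\ge\sqrt n$,
$$\mathbf P_{n,\beta}(\operatorname{Per}\ge t)\le e^{CJ\sqrt n}\sum_{i\ge t}e^{-cJi}.$$
This is at most $e^{-c'\beta t}$ when $t\ge C'\sqrt n$, for absolute constants $c',C'>0$. Theorem 1 is proved. ∎
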